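# A Sharp Threshold for Low-Dimensional Structure in Vector Configurations with Many Linear Dependencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Theorems of Sylvester–Gallai and Freiman type deduce low dimension from an abundance of local linear relations. Existing results give small dimension mainly when the relations cover a large share of all pairs, or when they form a nearly dense additive structure. We determine how many relations are needed, for every fixed pattern. To a pattern $P$ of complex vectors we attach the fractional covering number $\rho(P)$ of its cocircuits. We prove that if $n$ vectors contain $n^{\rho(P)+\tau}$ copies of $P$, then, for any fixed $\varepsilon>0$, a subspace of polylogarithmic dimension contains $n^{\tau-\varepsilon}$ of these copies. The exponent $\rho(P)$ is optimal for every $P$. The threshold is $n^{k/2}$ for minimal dependent sets of size $k$, and $n^{r/(r-1)}$ for arithmetic progressions of length $r$. For minimal dependent sets, and more generally for regular matroids, the dimension is $O((\log n)^{\alpha})$ with $\alpha<2$.

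## 1 Introduction

Vectors that satisfy many short linear relations tend to concentrate in a space of small dimension. The Sylvester–Gallai theorem is the classical instance. Its quantitative versions have been applied to incidence geometry and locally correctable codes (Barak et al., 2011; Dvir et al., 2014). In additive combinatorics, the same phenomenon appears in the weak polynomial Freiman–Ruzsa theorem, which finds a large subset of small dimension in every set of lattice points with small doubling (Gowers et al., 2025).

A basic difficulty is that relations can be numerous without producing any such subset. Consider the $n=\binom N2$ vectors $e_u-e_w$, $1\le u<w\le N$. Every $k$-cycle of the complete graph gives a minimal dependent set, so there are about $n^{k/2}$ such sets of size $k$. Yet a subspace of dimension $d$ contains only $O(d^2)$ of the vectors. The relations arise from shared labels $u,w$, and a structure theorem has to separate them from relations caused by low dimension.

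The available methods exclude this example through strong density assumptions. Design matrix bounds are effective when the relations are spread over a large fraction of all pairs. Additive methods need fixed coefficients and a count within a small power of the maximum. This leaves open the question of **how many copies of a given pattern force a polynomially large subset of very small dimension**. It is a linear-algebraic counterpart of the subgraph counting problem solved by Alon (1981) and Friedgut and Kahn (1998). We answer it for every fixed pattern over the complex numbers.

### 1.1 Configurations, patterns and related notations

A *configuration* is a list $v_1,\dots,v_n$ of nonzero vectors in a complex vector space of any dimension. Repetitions are allowed, and vectors are counted by their indices. A *pattern* is a fixed list $P=(p_1,\dots,p_k)$ of nonzero complex vectors.

A tuple $x=(x_1,\dots,x_k)\in[n]^k$ is an *image* of $P$ if there are a linear map $T$ on $\operatorname{span}P$ and nonzero scalars $w_1(x),\dots,w_k(x)$ such that
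$$
w_j(x)\,v_{x_j}=Tp_j,\qquad j=1,\dots,k. \tag{1.1}
$$
It is a *copy* of $P$ if $T$ can be taken injective. Both the map and the scalars may change from tuple to tuple, with no bound on their size.

A *$k$-circuit* is a minimal linearly dependent set of $k$ vectors. For $k\ge3$, the ordered $k$-circuits are exactly the copies of
$$
(e_1,\dots,e_{k-1},-e_1-\dots-e_{k-1}). \tag{1.2}
$$
Thus one pattern accounts for all $k$-circuits, whatever their coefficients.

### 1.2 Cocircuit covers of a pattern

Let
$$
\mathcal C=\{(\xi(p_1),\dots,\xi(p_k)):\xi\text{ a linear functional}\}\subseteq\mathbb C^k .
$$
A *cocircuit* is a minimal nonempty support of a vector in $\mathcal C$. Write $\mathcal D$ for the family of cocircuits. We use three elementary facts: every nonempty support contains a cocircuit, two vectors of $\mathcal C$ supported on the same cocircuit are proportional, and the vectors supported on cocircuits span $\mathcal C$.

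Define
$$
\rho(P)=\min\Big\{\sum_{j}c_j:\ c_j\ge0,\ \sum_{j\in D}c_j\ge1\text{ for all }D\in\mathcal D\Big\}. \tag{1.3}
$$
By linear programming duality,
$$
\rho(P)=\max\Big\{\sum_{D}z_D:\ z_D\ge0,\ \sum_{D\ni j}z_D\le1\text{ for all }j\Big\}. \tag{1.4}
$$
We call $P$ *unimodular* if its vectors are real and every cocircuit is the support of a vector in $\mathcal C\cap\{0,\pm1\}^k$.

For the pattern (1.2), $\mathcal C=\{y:\sum_jy_j=0\}$ and the cocircuits are the pairs. This pattern is unimodular. The choices $c_j=1/2$ and $z_D=1/(k-1)$ show that $\rho(P)=k/2$.

### 1.3 The threshold for low-dimensional structure

The paper makes three contributions. (1) We show that exceeding $n^{\rho(P)}$ copies by any fixed power of $n$ forces polynomially many copies into a subspace of polylogarithmic dimension. No assumption is made on how the copies are distributed. (2) For every pattern, we construct configurations with order $n^{\rho(P)}$ copies and no such subspace. (3) For circuits and arithmetic progressions, we also obtain the optimal exponent for the number of vectors in the subspace.

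### 1.4 Organization and more notations

Section 2 describes how the subspace is selected and states the main results. Section 3 gives applications, and Section 4 discusses what remains open. The proofs are in the supplementary materials at the end of the paper.

Logarithms are natural and $H$ is Shannon entropy. For a law $\nu$ on tuples, $\nu_j$ is its $j$th marginal. For a set $\mathcal H$ of tuples and a subspace $W$, we write $\mathcal H_W$ for the tuples in $\mathcal H$ whose vectors all lie in $W$.

## 2 Entropy framework for locating a low-dimensional part

### 2.1 Selection procedure

Let $\mathcal H\subseteq[n]^k$ be nonempty, and let $n_j\le n$ be the number of indices that occur in position $j$. We view the entries of a random tuple in $\mathcal H$ as $k$ categorical variables. Given positive weights $c_1,\dots,c_k$, let $\mu$ maximize
$$
F(\nu)=H(\nu)-\sum_{j=1}^kc_jH(\nu_j) \tag{2.1}
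$$
over all laws $\nu$ on $\mathcal H$. A maximizer exists by compactness. Let $X=(X_1,\dots,X_k)$ have law $\mu$, put $B_j=\operatorname{supp}\mu_j$, and define
$$
W=\operatorname{span}\{v_a:a\in B_1\cup\dots\cup B_k\}. \tag{2.2}
$$
Comparison with the uniform law on $\mathcal H$ gives
$$
\log|\mathcal H_W|\ \ge\ H(\mu)\ \ge\ F(\mu)\ \ge\ \log|\mathcal H|-\sum_jc_j\log n_j. \tag{2.3}
$$
So $W$ contains many tuples, and the task is to bound its dimension. The next proposition records the only consequence of maximality needed for that bound. It is a form of the known duality between entropy inequalities and Brascamp–Lieb inequalities (Friedgut, 2004; Carlen and Cordero-Erausquin, 2009).

**Proposition 1.** *For all functions $f_j:B_j\to\mathbb R$,*
$$
\log\mathbb E\exp\Big(\sum_jc_jf_j(X_j)\Big)\le\sum_jc_j\log\mathbb E\,e^{f_j(X_j)}. \tag{2.4}
$$

**Remark 1.** Expanding (2.4) to second order gives $\operatorname{Var}(\sum_jc_jf_j(X_j))\le\sum_jc_j\operatorname{Var}f_j(X_j)$. This limits the canonical correlations among the blocks of indicator variables of $X_1,\dots,X_k$. On the other hand, every linear functional on $W$ supplies functions of these variables that are tied together by (1.1). The full inequality (2.4) shows that there is room for only a few independent functionals.

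### 2.2 Main results on the selected subspace

**Assumption 1.** Every tuple in $\mathcal H$ is an image of $P$.

**Assumption 2.** The weights are positive and $\sigma:=\min_{D\in\mathcal D}\sum_{j\in D}c_j>1$.

Assumption 2 is the constraint in (1.3) with some slack. Neither assumption restricts the degrees or codegrees of $\mathcal H$.

**Theorem 1.** *Under Assumptions 1–2, there are constants $C,\alpha$, depending only on $P$ and the weights, such that the subspace (2.2) satisfies*
$$
\dim W\le C(1+\log n)^{\alpha},\qquad |\mathcal H_W|\ge\frac{|\mathcal H|}{\prod_jn_j^{c_j}} .
$$
*If $P$ is unimodular, one can take*
$$
\alpha=2-\frac{2\log\sigma}{\log\big(\sum_jc_j+\log(2k)\big)}<2 .
$$

The matching construction adapts the product construction of Friedgut and Kahn (1998). It uses one label for each cocircuit.

**Theorem 2.** *Let $P$ be a pattern with $h$ cocircuits, and let $n\ge k$. There is a configuration of at most $n$ vectors with at least $2^{-h}(n/k)^{\rho(P)}$ copies of $P$, in which every subspace of dimension $d\ge1$ contains at most $kd^{h}$ vectors.*

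Adding $\varepsilon/k$ to each weight of an optimal solution of (1.3) gives weights that satisfy Assumption 2. The two theorems therefore identify the threshold.

**Corollary 1.** *Fix a pattern $P$ and $0<\varepsilon<\tau$. If $n$ vectors contain at least $n^{\rho(P)+\tau}$ copies of $P$, then a subspace of dimension at most $C(1+\log n)^{\alpha}$ contains at least $n^{\tau-\varepsilon}$ copies, and hence at least $n^{(\tau-\varepsilon)/k}$ vectors. Here $C$ and $\alpha$ depend only on $P$ and $\varepsilon$.*

*In contrast, there are configurations of at most $n$ vectors with $\Omega(n^{\rho(P)})$ copies in which every subspace of dimension $n^{o(1)}$ contains only $n^{o(1)}$ vectors.*

### 2.3 Comparison with other approaches (design matrices and additive methods)

Barak et al. (2011) showed that $\Omega(n^2)$ collinear triples, with each pair in boundedly many triples, force $\Omega(n)$ points into a flat of bounded dimension. Dvir et al. (2014) proved the dimension bound $12/\delta$ when every point is joined to a $\delta$ fraction of the others by lines containing a third point. Later developments include Dvir and Hu (2016), Dvir (2026), and Kroeker and Lund (2026). For $n^{3/2+\tau}$ evenly distributed three-point lines with $0<\tau<1/2$, the bound $12/\delta$ has order $n^{1/2-\tau}$. It concerns the entire configuration. Theorem 1 passes to a polynomially large part and obtains dimension $o(\log^2n)$.

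Gowers et al. (2025) proved that a finite $S\subset\mathbb Z^N$ with $|S+S|\le K|S|$ has a subset of density $K^{-O(1)}$ and dimension $O(\log K)$. Through the Balog–Szemerédi–Gowers theorem, this applies to sets with $n^2/K$ three-term progressions when $K$ is at most a sufficiently small power of $n$. In that range their dimension bound is stronger than ours. Theorem 1 reaches the threshold, treats every pattern, and allows the scalars in (1.1) to vary.

Several ingredients of our proof have precedents. An entropy-extremal distribution is central to Gowers et al. (2025). Arora et al. (2015) relate expansion of small sets to the number of large eigenvalues. Rescaling the relations is the basic step in design matrix bounds, and our version is close to max-balancing (Schneider and Schneider, 1991). The passage from pointwise bounds to a dimension bound goes back to Grothendieck (1954). The step that connects these ingredients is the recursion (S.4), which turns the cocircuit condition into a tail bound for every linear functional on $W$.

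## 3 Applications

### 3.1 Circuits of a fixed size

**Corollary 2.** *Let $k\ge3$ and $0<\varepsilon<1$. There are $C$ and $\alpha<2$, depending only on $k$ and $\varepsilon$, with the following property. If every subspace of dimension at most $C(1+\log n)^\alpha$ contains at most $m$ of the vectors $v_1,\dots,v_n$, then the number of $k$-circuits is at most*
$$
m^k\,(n/m)^{k/2+\varepsilon}.
$$

Repeating each vector of Theorem 2 the same number of times shows that this bound is optimal up to $\varepsilon$ and polylogarithmic factors. The corollary holds over every field of characteristic zero, because the field generated by the coordinates embeds in $\mathbb C$.

As an illustration, suppose that every $d$-dimensional subspace contains at most $e^{O(\sqrt d)}$ vectors. Since $\alpha<2$, we have $m=n^{o(1)}$, so there are at most $n^{k/2+o(1)}$ circuits of size $k$. The complete graph attains this exponent.

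The dimension in Corollary 2 cannot be made smaller than logarithmic.

**Proposition 2.** *Let $k\ge3$ and $0<\tau<k/2-1$. There is $a>0$ such that, for infinitely many $n$, some configuration of $n$ vectors has at least $n^{k/2+\tau}$ circuits of size $k$, while every subspace containing $m$ of its vectors has dimension at least $a\log m$.*

### 3.2 Regular matroids

A loopless regular matroid $M$ is represented by a totally unimodular matrix, whose columns form a unimodular pattern $P$. Any two representations of $M$ over $\mathbb C$ differ by a linear isomorphism and by rescaling the vectors (Brylawski and Lucas, 1976; see Oxley, 2011). Hence every restriction isomorphic to $M$ is, after ordering, a copy of $P$. Corollary 1 thus gives the threshold for restrictions isomorphic to $M$, with $\alpha<2$.

For the cycle matroid of a connected graph, $\rho(P)$ is the least total edge weight that gives every cut weight at least one. If the graph is Hamiltonian with $q\ge3$ vertices, then $\rho(P)=q/2$. Indeed, weight $1/2$ on a Hamilton cycle is feasible in (1.3), and weight $1/2$ on each vertex star is feasible in (1.4).

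### 3.3 Arithmetic progressions

**Corollary 3.** *Let $r\ge3$, $\varepsilon>0$ and $K\ge1$. Suppose that a set $S\subset\mathbb C^N$ of $n$ points contains at least $n^2/K$ nonconstant ordered arithmetic progressions of length $r$. Then an affine subspace of dimension at most $C(1+\log n)^\alpha$ contains at least*
$$
n\,K^{-\frac{r-1}{r-2}-\varepsilon}
$$
*points of $S$, where $C$ and $\alpha$ depend only on $r$ and $\varepsilon$. The number $(r-1)/(r-2)$ cannot be decreased.*

In particular, the threshold for progressions of length $r$ is $n^{r/(r-1)}$. Its exponent tends to one as $r$ grows.

## 4 Conclusions and discussions

We have determined, for every complex pattern, the exponent at which its copies force a polynomially large subset of polylogarithmic dimension. The upper bound comes from a fractional cover of the cocircuits, and the extremal configurations come from the dual packing.

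Two refinements are not settled here. First, for circuits we leave a gap between the lower bound of order $\log n$ and the upper bound of order $(\log n)^\alpha$ with $\alpha<2$. We do not know whether $O(\log n)$ always suffices. Second, a nonregular matroid can have infinitely many inequivalent representations, as four collinear points do. Our theorem treats each fixed representation, but its constants depend on that representation through Lemma 1. It does not give the threshold when all representations are counted together.

## SUPPLEMENTARY MATERIALS

### A. Proof of Proposition 1

For probability vectors $q=(q_1,\dots,q_k)$ on $[n]$, put
$$
Z(q)=\sum_{x\in\mathcal H}\prod_jq_j(x_j)^{c_j}.
$$
If $Z(q)>0$, let $\nu(x)=Z(q)^{-1}\prod_jq_j(x_j)^{c_j}$ on $\mathcal H$. Gibbs' inequality gives
$$
H(\nu)=\log Z(q)-\sum_jc_j\mathbb E_{\nu_j}\log q_j\ \ge\ \log Z(q)+\sum_jc_jH(\nu_j).
$$
Therefore
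$$
Z(q)\le e^{F(\mu)}\quad\text{for every }q. \tag{S.1}
$$

Let $Z_0=Z(\mu_1,\dots,\mu_k)$ and $\pi(x)=Z_0^{-1}\prod_j\mu_j(x_j)^{c_j}$ on $\mathcal H$. The law $\pi$ is positive on the support of $\mu$, and
$$
F(\mu)=\log Z_0-\mathrm{KL}(\mu\|\pi).
$$
Together with (S.1), this forces $\mu=\pi$ and $Z_0=e^{F(\mu)}$.

Now take $q_j(a)=\mu_j(a)e^{f_j(a)}/\mathbb Ee^{f_j(X_j)}$ on $B_j$, and $q_j=0$ elsewhere. Since $\mu=\pi$,
$$
\frac{\mathbb E\exp\big(\sum_jc_jf_j(X_j)\big)}{\prod_j\big(\mathbb Ee^{f_j(X_j)}\big)^{c_j}}=\frac{Z(q)}{Z_0}\le1 .
$$
This is (2.4). ∎

### B. Two auxiliary lemmas

The first lemma makes Assumption 2 quantitative.

**Lemma 1.** *There are $\theta\in(0,1]$ and $\gamma\in[1/\sigma,1)$, depending only on $P$ and the weights, such that*
$$
|y_j|^\theta\le\gamma\sum_{i=1}^kc_i|y_i|^\theta\qquad\text{for all }y\in\mathcal C\text{ and }j\in[k]. \tag{S.2}
$$
*If $P$ is unimodular, one can take $\theta=1$ and $\gamma=1/\sigma$.*

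*Proof.* For each pair $(j,I)$ with $p_j\in\operatorname{span}\{p_i:i\in I\}$, fix a representation $p_j=\sum_{i\in I}a_ip_i$. There are finitely many pairs, so some $R\ge1$ bounds all the sums $\sum_i|a_i|$.

Let $y\in\mathcal C$ have $y_j\ne0$, and put $I=\{i:|y_i|<|y_j|/R\}$. If $p_j$ were in the span of $\{p_i:i\in I\}$, the chosen representation would give $|y_j|<|y_j|$. Hence some functional vanishes on these $p_i$ and not on $p_j$. The corresponding vector of $\mathcal C$ has nonempty support disjoint from $I$, and this support contains a cocircuit $D$. Thus
$$
\sum_ic_i|y_i|^\theta\ge\sum_{i\in D}c_i|y_i|^\theta\ge\sigma R^{-\theta}|y_j|^\theta .
$$
Choose $\theta\in(0,1]$ with $R^\theta\le\sqrt\sigma$, and set $\gamma=\sigma^{-1/2}$.

Suppose now that $P$ is unimodular. Every vector $y$ in a real subspace is a sum of vectors of minimal support in that subspace whose nonzero entries have the same signs as those of $y$ (Rockafellar, 1969). So a real $y\in\mathcal C$ can be written as $\sum_sa_sy^s$, where $a_s>0$, each $y^s\in\{0,\pm1\}^k$ has a cocircuit as its support, and $|y_i|=\sum_sa_s|y_i^s|$. It follows that
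$$
\sum_ic_i|y_i|\ge\sigma\sum_sa_s\ge\sigma|y_j|.
$$
For complex $y$, multiply by a unit scalar to make $y_j$ real, and apply this inequality to $\operatorname{Re}y\in\mathcal C$. ∎

The second lemma handles the unbounded scalars in (1.1). Fix one choice of $w(x)$ for each $x\in\mathcal H$.

**Lemma 2.** *There are functions $\lambda_j:B_j\to(0,\infty)$ such that the events*
$$
M_j=\Big\{|w_j(X)|\lambda_j(X_j)=\max_i|w_i(X)|\lambda_i(X_i)\Big\}
$$
*satisfy $\mathbb P(M_j\mid X_j=a)\ge1/(2k)$ for every $j$ and every $a\in B_j$.*

*Proof.* For arrays $u=(u_j(a))_{j\in[k],\,a\in B_j}$ with nonnegative entries, define
$$
\Phi(u)=\mathbb E\max_i\big\{\log|w_i(X)|+u_i(X_i)\big\}-\frac1{2k}\sum_i\mathbb Eu_i(X_i).
$$
A maximum is at least an average, so
$$
\Phi(u)\ge\frac1k\sum_i\mathbb E\log|w_i(X)|+\frac1{2k}\sum_i\mathbb Eu_i(X_i).
$$
Each $\mu_j(a)$ with $a\in B_j$ is positive. Hence $\Phi$ tends to infinity as $u$ tends to infinity in the nonnegative orthant, and it attains its minimum there.

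Let $u$ be a minimizer and set $\lambda_j=e^{u_j}$. Increasing one coordinate $u_j(a)$ is always feasible. The right derivative of $\Phi$ in that coordinate is
$$
\mathbb P(X_j=a,\ M_j)-\frac{\mu_j(a)}{2k},
$$
including when the maximum has ties. This derivative must be nonnegative. ∎

### C. Proof of Theorem 1

The bound on $|\mathcal H_W|$ is (2.3). To bound the dimension, take $\theta,\gamma$ from Lemma 1 and $\lambda_j$ from Lemma 2. Put
$$
c=\sum_jc_j,\qquad \Gamma=c+\log(2k),\qquad \kappa=\frac{\log(1/\gamma)}{\log\Gamma},\qquad \alpha=\frac{2(1-\kappa)}{\theta}.
$$
Since $\Gamma>c\ge\sigma\ge1/\gamma>1$, we have $0<\kappa<1$.

For a linear functional $\xi$ on $W$, define
$$
g_j(a)=\frac{\xi(v_a)}{\lambda_j(a)}\quad(a\in B_j),\qquad \|\xi\|^2=\sum_j\mathbb E|g_j(X_j)|^2 .
$$
By (2.2), this is a Hilbert norm on $W^*$. In Steps 1–3, fix $\xi\neq0$ and write
$$
G_j=|g_j|^\theta,\qquad \Lambda(t)=\max_j\log\mathbb Ee^{tG_j(X_j)}\quad(t\ge0).
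$$

**Step 1: A recursion for exponential moments.** By (1.1), the vector with entries
$$
y_i=w_i(X)\xi(v_{X_i})=w_i(X)\lambda_i(X_i)g_i(X_i)
$$
belongs to $\mathcal C$. Apply (S.2) and divide by $(|w_j(X)|\lambda_j(X_j))^\theta$. On $M_j$ this factor is the largest of the $k$ corresponding factors. Therefore
$$
G_j(X_j)\le\gamma\sum_ic_iG_i(X_i)\qquad\text{on }M_j. \tag{S.3}
$$
Using Lemma 2, then (S.3), and then Proposition 1, we obtain
$$
\mathbb Ee^{tG_j(X_j)/\gamma}
\le2k\,\mathbb E\big[\mathbf 1_{M_j}e^{tG_j(X_j)/\gamma}\big]
\le2k\,\mathbb E\exp\Big(\sum_ic_i\,tG_i(X_i)\Big)
\le2k\,e^{c\Lambda(t)} .
$$
Thus
$$
\Lambda(t/\gamma)\le c\Lambda(t)+\log(2k). \tag{S.4}
$$
The function $\Lambda$ is continuous, vanishes at zero and tends to infinity. Choose $t_0>0$ with $\Lambda(t_0)=1$. Induction in (S.4) gives
$$
\Lambda(t_0\gamma^{-l})\le\Gamma^l,\qquad l=0,1,2,\dots. \tag{S.5}
$$

**Step 2: A lower bound on the norm.** Choose $j$ with $\mathbb Ee^{t_0G_j(X_j)}=e$, and let $\beta=\mathbb P(t_0G_j(X_j)>1/2)$. Hölder's inequality and (S.5) with $l=1$ give
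$$
e\le e^{1/2}+\big(\mathbb Ee^{t_0G_j(X_j)/\gamma}\big)^{\gamma}\beta^{1-\gamma}\le e^{1/2}+e^{\gamma\Gamma}\beta^{1-\gamma}.
$$
As $e-e^{1/2}>1$, it follows that $\beta\ge\beta_0:=\exp(-\gamma\Gamma/(1-\gamma))$. Hence
$$
\|\xi\|^2\ge\beta_0\,(2t_0)^{-2/\theta}. \tag{S.6}
$$

**Step 3: A pointwise bound.** Now let $j$ be arbitrary, fix $a\in B_j$, and set
$$
L=L_j(a)=1+\log\frac1{\mu_j(a)}\ge1.
$$
Take the integer $l\ge0$ with $\Gamma^l\le L<\Gamma^{l+1}$. Keeping only the term $X_j=a$ in the expectation bounded by (S.5) gives
$$
t_0\gamma^{-l}G_j(a)\le\Gamma^l+\log\frac1{\mu_j(a)}\le2L .
$$
Since $\gamma^{l+1}=\Gamma^{-\kappa(l+1)}<L^{-\kappa}$, we get $t_0G_j(a)\le2\gamma^{-1}L^{1-\kappa}$. Raise this to the power $2/\theta$ and use (S.6):
$$
|g_j(a)|^2\le C_0\,L_j(a)^{\alpha}\,\|\xi\|^2,\qquad C_0=\beta_0^{-1}(4/\gamma)^{2/\theta}. \tag{S.7}
$$
The constant $C_0$ does not depend on $\xi$ or on the configuration.

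**Step 4: The dimension.** Let $d=\dim W$, and let $\xi_1,\dots,\xi_d$ be an orthonormal basis of $W^*$. By (S.7),
$$
\sum_{s=1}^d\frac{|\xi_s(v_a)|^2}{\lambda_j(a)^2}=\sup_{\|\xi\|=1}\frac{|\xi(v_a)|^2}{\lambda_j(a)^2}\le C_0L_j(a)^\alpha .
$$
Average over $a\sim\mu_j$ and sum over $j$. The left side becomes $\sum_s\|\xi_s\|^2=d$, so
$$
d\le C_0\sum_j\mathbb EL_j(X_j)^\alpha .
$$
Each $\mu_j$ has at most $n$ atoms. For $u\ge0$, therefore,
$$
\mathbb P\big(L_j(X_j)>1+\log n+u\big)=\mathbb P\big(\mu_j(X_j)<e^{-u}/n\big)\le e^{-u}.
$$
Consequently,
$$
d\le kC_0\int_0^\infty(1+\log n+u)^\alpha e^{-u}\,du\le kC_0(1+\log n)^\alpha\int_0^\infty(1+u)^\alpha e^{-u}\,du .
$$
This is the required bound. For unimodular $P$, the values $\theta=1$ and $\gamma=1/\sigma$ give the stated $\alpha$. ∎

### D. Proof of Theorem 2

Let $(z_D)$ be optimal in (1.4). For each cocircuit $D$, choose a functional $\xi_D$ on $\operatorname{span}P$ such that $(\xi_D(p_j))_j$ has support $D$. Put
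$$
N_D=\lfloor(n/k)^{z_D}\rfloor\ge\tfrac12(n/k)^{z_D}.
$$
Work in a space with basis $\{e_{D,s}:D\in\mathcal D,\ s\in[N_D]\}$. For each $j$ and each choice of labels $(s_D)_{D\ni j}$, include the vector
$$
\sum_{D\ni j}\xi_D(p_j)\,e_{D,s_D}. \tag{S.8}
$$
The functionals $\xi_D$ span the dual of $\operatorname{span}P$, so these vectors are nonzero. For each $j$ there are $\prod_{D\ni j}N_D\le n/k$ of them.

A full choice of labels $s=(s_D)_{D\in\mathcal D}$ defines an injective linear map
$$
T_s(p)=\sum_D\xi_D(p)e_{D,s_D}.
$$
The vector $T_sp_j$ is (S.8), so $s$ gives a copy of $P$. Different choices give different tuples. The number of copies is thus at least $\prod_DN_D\ge2^{-h}(n/k)^{\rho(P)}$.

Finally, consider the vectors of the configuration that lie in a given $d$-dimensional subspace. Choose at most $d$ of them that span the rest. For each $D$, the chosen vectors use at most $d$ labels, and no vector in their span uses another label. Hence the subspace contains at most $d^h$ vectors for each $j$. ∎

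### E. Proofs for Section 3

**Proof of Corollary 2.** Let $\mathcal H$ be the set of ordered $k$-circuits, which we may assume nonempty. Apply Theorem 1 to (1.2) with $c_j=1/2+\varepsilon/k<1$. Every $B_j$ indexes vectors in $W$, so $|B_j|\le m$. Subadditivity of entropy gives
$$
F(\mu)\le\sum_j(1-c_j)H(\mu_j)\le(k/2-\varepsilon)\log m .
$$
By (2.3), $|\mathcal H|\le n^{k/2+\varepsilon}m^{k/2-\varepsilon}$. ∎

**Proof of Proposition 2.** A $d$-dimensional subspace contains at most $|I|^d$ points of a grid $I^s$, because its projection onto some $d$ coordinates is injective.

Take the nonzero integer points of $[-kL,kL]^s$, where $L\ge1$ and $s\ge k$. Then $n=(2kL+1)^s-1$, and the dimension claim holds with $a=1/\log(2kL+1)$. The number of linearly independent $(k-1)$-tuples of integer points in $[-L,L]^s$ is at least
$$
\big((2L+1)^s-(2L+1)^{k-2}\big)^{k-1}\ge2^{-k}(2L+1)^{s(k-1)} .
$$
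Adjoining the negative of the sum turns each such tuple into a $k$-circuit, and each circuit arises at most $k!$ times. Since $k/2+\tau<k-1$, we can fix $L$ with
$$
(k-1)\log(2L+1)>(k/2+\tau)\log(2kL+1).
$$
For all large $s$ there are then at least $n^{k/2+\tau}$ circuits. ∎

**Proof of Corollary 3.** Lift each $a\in S$ to $(1,a)$. Nonconstant progressions become copies of the pattern $p_j=(1,j)$, $j=1,\dots,r$. Its cocircuits are the complements of single positions, so $\rho(P)=r/(r-1)$. Choose $c$ with
$$
\frac r{r-1}<c<2,\qquad\frac1{2-c}\le\frac{r-1}{r-2}+\varepsilon,
$$
and apply Theorem 1 to the set of progressions with $c_j=c/r$.

Let $m$ be the number of lifted points in $W$. Any two positions determine a progression, so $H(\mu)\le H(\mu_i)+H(\mu_j)$ for $i\ne j$. Averaging over pairs and using (2.3), we get
$$
(2-c)\log n-\log K\le F(\mu)\le\frac{2-c}{r}\sum_jH(\mu_j)\le(2-c)\log m .
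$$
Hence $m\ge nK^{-1/(2-c)}$. These points lie in the affine subspace $\{a:(1,a)\in W\}$.

For optimality, let $V$ be the configuration (S.8) for this pattern, with size parameter $n_0$ and $z_D=1/(r-1)$. Its vectors are distinct, and $|V|\asymp n_0$. Each tuple $(T_sp_1,\dots,T_sp_r)$ is a nonconstant arithmetic progression. So $V$ satisfies the hypothesis with $K\asymp n_0^{(r-2)/(r-1)}$. By Theorem 2, every affine subspace of polylogarithmic dimension contains only polylogarithmically many points of $V$. An exponent smaller than $(r-1)/(r-2)$ would require a positive power of $n_0$. ∎
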